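\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=24mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathsf E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Cap}{\operatorname{Cap}}

\title[Szeg\H{o}--Widom asymptotics on a continuum]{Szeg\H{o}--Widom asymptotics on a continuum:\\ a necessary and sufficient condition}
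\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the planar continua whose Chebyshev polynomials obey the norm asymptotics known for smooth curves and analytic arcs. On every continuum, the lower limit of the Widom factors is at least an explicit constant in $[1,2]$. The Widom factors converge to this constant if and only if the Green's function is, in harmonic measure, asymptotically piecewise linear near the set. The same condition is equivalent to Szeg\H{o}--Widom asymptotics for all residual polynomials with positive continuous weights. For quasidisks and quasiconformal arcs, it reduces to a little Bloch condition in the mean. As applications, we find non-rectifiable curves on which Faber's limit persists and curves on which the Widom factors diverge, and we show that the formula fails on the von Koch arc along every subsequence.
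\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\E\subset\C$ is a \emph{continuum}, by which we mean a compact connected set with more than one point and with connected complement $\Omega:=\overline\C\setminus\E$. We write $\|\cdot\|_\E$ for the supremum norm on $\E$ and $\cP_n$ for the polynomials of degree at most $n$. A \emph{weight} is a continuous function $w:\E\to(0,\infty)$.

Fix $z_0\in\Omega$. Among the $P\in\cP_n$ with $\|wP\|_\E\le1$, exactly one makes $P(z_0)$ positive and as large as possible, where $P(\infty)$ stands for the coefficient of $z^n$. This is the \emph{weighted residual polynomial} $R_n^{\E,w}(\cdot,z_0)$. For $w\equiv1$ and $z_0=\infty$ it is a multiple of the monic Chebyshev polynomial $T_n$, whose size is measured by the \emph{Widom factor}
\[
\cW_n(\E):=\frac{\|T_n\|_\E}{\Cap(\E)^n}\ge 1.
\]

To describe what is known, we need some potential theory. Let $\psi$ map $\{|v|>1\}$ conformally onto $\Omega$, with $\psi(\infty)=\infty$ and $\psi'(\infty)>0$, and put
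\[
\phi:=\psi^{-1},\qquad g:=\log|\phi|,\qquad \Psi(s):=\psi(e^s)\quad(\Re s>0).
\]
Thus $g$ is the Green's function with pole at infinity, and we set $g=0$ on $\E$. Let $m$ be normalized Lebesgue measure on $\R/2\pi\Z$. The radial limit $\gamma(\theta):=\Psi(0+i\theta)$ exists a.e., and it carries $m$ to the equilibrium measure $\omega$ of $\E$.

Disintegrate $m=\int m_z\,d\omega(z)$ along the fibres of $\gamma$. Only countably many fibres contain more than two points \cite[Ch.~2]{Pom92}. Hence for $\omega$-a.e.\ $z$ the probability measure $m_z$ is carried by a set $\cA(z)$ of one or two atoms, the \emph{sides} of $z$. We define
\begin{equation}\label{eq:nu}
\rho(\theta):=m_{\gamma(\theta)}(\{\theta\})\in(0,1],\qquad
\nu(\E):=\exp\Bigl(-\int\log\rho\,dm\Bigr)\in[1,2].
\end{equation}
On a closed Jordan domain, $\rho\equiv1$. On a smooth arc, $\rho$ takes the values $\partial_{n_\pm}g/(\partial_{n_+}g+\partial_{n_-}g)$ on the two sides. This paper is about the formula
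\begin{equation}\label{eq:formula}
\lim_{n\to\infty}\cW_n(\E)=\nu(\E).
\end{equation}

For Jordan domains, \eqref{eq:formula} says that $\cW_n(\E)\to1$. Faber \cite{Faber} proved this for analytic boundaries and Widom \cite{Widom} for $C^{2+}$ boundaries. It is now known for $C^{1+}$ boundaries \cite{BEZ} and for piecewise Dini-smooth ones \cite{MDRW}.

For arcs, Widom expected the limit $2$, but Thiran and Detaille \cite{TD} found $2\cos^2(\alpha/4)$ on a circular arc of opening $2\alpha$. Eichinger \cite{Eich} treated residual polynomials on circular arcs, and Christiansen, Eichinger, Rubin and Zinchenko \cite{CERZ} added weights. Christiansen, Simon and Zinchenko \cite{CSZ} conjectured \eqref{eq:formula} for smooth arcs, and a weighted residual version was proposed in \cite{BEZ}. Recently, Buchecker, Eichinger, Rubin and Wennman \cite{BERW} proved \eqref{eq:formula} for analytic arcs. Certain symmetric trees are covered by \cite{CER,CERZ}.

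Some hypothesis is needed. On connected polynomial Julia sets the Widom factors are constant along a geometric sequence of degrees \cite{KB}, and this produces Jordan domains that violate \eqref{eq:formula}. For rough sets in general, the results we are aware of are upper bounds. In particular, Andrievskii \cite{And} showed that $\cW_n(\E)$ is bounded on quasidisks and quasiconformal arcs, and is $O(\log n)$ on every continuum.

We determine exactly when \eqref{eq:formula} holds. Choose a point at random, with respect to harmonic measure, on the level curve $g=1/n$, and magnify $ng$ around it. We call $\E$ \emph{flat in measure} if the result converges in probability to the piecewise linear function seen near a straight line (Definition~\ref{def:flat}). Theorem~\ref{thm:main} states that, for every continuum,
\[
\liminf_{n\to\infty}\cW_n(\E)\ge\nu(\E),\qquad\text{and}\qquad
\cW_n(\E)\to\nu(\E)\iff\E\text{ is flat in measure}.
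\]
Flatness is also equivalent to Szeg\H{o}--Widom asymptotics for all weighted residual polynomials. It is strictly weaker than rectifiability.

Several of our tools are borrowed. Magnifying a Green's function is a standard device in the study of harmonic measure; see, e.g., \cite{KT}. Measures that annihilate $\cP_{n-1}$ are the extremal signatures used in \cite{BERW} to bound $\cW_n$ from below, and we use them for the upper bound. The constraint $|F_+|+|F_-|\le1$ on the limit functions is also taken from \cite{BERW}. Our estimate for Cauchy transforms adapts the Marcinkiewicz integral, Cotlar's inequality and Peetre's maximal function from real-variable harmonic analysis.

\subsection{Outline}
In Section~\ref{sec:main} we state the characterization and apply it to several classes of curves and arcs. Section~\ref{sec:green} contains the geometric estimates, which hold for every continuum. In Section~\ref{sec:limits} we prove the lower bound and the sufficiency of flatness.

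Necessity is proved in Section~\ref{sec:converse}. There we show that \eqref{eq:formula} forces the magnified Green's function to have the form $\log^+|f|$ with $f$ entire. Comparing the degrees $n$ and $\lfloor\sqrt2\,n\rfloor$ removes the zeros of $f$, and a density argument then gives flatness.

\section{Chebyshev polynomials on rough curves and arcs}\label{sec:main}

\subsection{Main Result}
Put
\[
z_n(\theta):=\Psi(1/n+i\theta),\qquad \tau_n(\theta):=\Psi'(1/n+i\theta)/n .
\]
The number $|\tau_n(\theta)|$ is comparable to $\dist(z_n(\theta),\E)$. The magnified Green's function and its model are
\[
G_{n,\theta}(u):=n\,g\bigl(z_n(\theta)+\tau_n(\theta)(u-1)\bigr),\qquad
\Lambda_\rho(u):=(\Re u)^++\frac{1-\rho}{\rho}\,(\Re u)^-,
\]
where $x^\pm=\max(\pm x,0)$.

\begin{definition}\label{def:flat}
The continuum $\E$ is \emph{flat in measure} if, for every $R>0$,
\[
\beta_{n,R}(\theta):=\max_{|u|\le R}\bigl|G_{n,\theta}(u)-\Lambda_{\rho(\theta)}(u)\bigr|
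\]
tends to $0$ in $m$-measure as $n\to\infty$.
\end{definition}

By Lemma~\ref{lem:cone}, $\beta_{n,R}\to0$ holds automatically a.e.\ on $\{\rho<1\}$. Flatness is therefore a condition on the one-sided points, where the model is $(\Re u)^+$.

For a function $F$ on $\Omega$ we write $F[s]:=F(\Psi(s))$, and $F[i\theta]$ for the radial limit. Let $\cB(w)$ be the set of bounded analytic functions $F$ on $\Omega$ such that
\[
w(z)\sum_{\theta\in\cA(z)}|F[i\theta]|\le1\quad\text{for $\omega$-a.e. }z.
\]

Given $z_0\in\Omega$, let $m^{z_0}$ be the harmonic measure of $\{|v|>1\}$ at $\phi(z_0)$. Disintegrating $m^{z_0}$ instead of $m$ gives the same sides, now with masses $\rho_{z_0}$. Let $S_{w,z_0}$ be the outer function on $\Omega$ with
\[
|S_{w,z_0}[i\theta]|=\frac{\rho_{z_0}(\theta)}{w(\gamma(\theta))},\qquad S_{w,z_0}(z_0)>0.
\]
Finally, let $b$ be the unimodular multiple of $1/\phi$ that is positive at $z_0$, with $b=1/\phi$ if $z_0=\infty$.

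\begin{theorem}\label{thm:main}
Every continuum $\E$ satisfies $\liminf_{n\to\infty}\cW_n(\E)\ge\nu(\E)$. Moreover, the following are equivalent.
\begin{itemize}
\item[(i)] $\E$ is flat in measure.
\item[(ii)] $\cW_n(\E)\to\nu(\E)$.
\item[(iii)] For every weight $w$ and every $z_0\in\Omega$,
\[
b^n\,R_n^{\E,w}(\cdot,z_0)\longrightarrow S_{w,z_0}\quad\text{locally uniformly in }\Omega .
\]
\item[(iv)] For every weight $w$, each $F\in\cB(w)$ is the locally uniform limit of a sequence $P_n\phi^{-n}$ with $P_n\in\cP_n$ and $\|wP_n\|_\E\le1$.
\end{itemize}
\end{theorem}

On an arc, Szeg\H{o}'s theorem identifies $S_{1,z_0}(z_0)$ with the value of the reproducing kernel in the conjecture of \cite{BEZ}; see the remark closing \cite[Section 3]{CERZ}. So (iii), evaluated at $z_0$, is the formula predicted there.

The next theorem shows what flatness means for some familiar classes of sets.

\begin{theorem}\label{thm:examples}
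\leavevmode
\begin{itemize}
\item[(a)] If $\partial\E$ has finite length, then \eqref{eq:formula} holds. The limit equals $2$ if and only if $\rho=1/2$ a.e.
\item[(b)] If $\E$ is a closed quasidisk or a quasiconformal arc, then \eqref{eq:formula} holds if and only if
\begin{equation}\label{eq:bloch}
\lim_{r\downarrow1}\,(r-1)\int\Bigl|\frac{\psi''}{\psi'}(re^{i\theta})\Bigr|\,dm(\theta)=0 .
\end{equation}
\item[(c)] Let $\psi'(v)=\exp\sum_{k\ge1}a_kv^{-2^k}$ with $\sup_k|a_k|$ sufficiently small. Then $\cW_n(\E)\to1$ if and only if $a_k\to0$, whereas $\partial\E$ is non-rectifiable whenever $\sum|a_k|^2=\infty$. If $a_k\not\to0$ and the sequence $(a_k)$ has arbitrarily long runs of zeros, then $\cW_n(\E)$ diverges.
\item[(d)] If $\E$ is the von Koch arc or the closed snowflake domain, then
\[
\nu(\E)=1<\liminf_{n\to\infty}\cW_n(\E).
\]
\end{itemize}
\end{theorem}

For a finite connected union of analytic arcs, the condition $\rho=1/2$ in (a) is the $S$-property. This is the criterion for the limit $2$ suggested in \cite{CER,CERZ}.

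\subsection{Proof of Theorem~\ref{thm:examples}}
We use Theorem~\ref{thm:main} together with some lemmas from later sections, none of which depends on this subsection. Here and below,
\begin{equation}\label{eq:local}
u_{n,\theta}(z):=1+\frac{z-z_n(\theta)}{\tau_n(\theta)},\qquad
\Psi_{n,\theta}(\xi):=u_{n,\theta}\bigl(\Psi(i\theta+\xi/n)\bigr),\quad \Re\xi>0.
\end{equation}

(a) If $\partial\E$ has finite length, then $\psi'$ belongs to the Hardy class $H^1$ \cite[Ch.~10]{Pom92}. It therefore has finite non-zero angular limits a.e., and Lemma~\ref{lem:cone} gives flatness. The integrand in $\log\nu(\E)=-\int\sum_{\cA(z)}\rho\log\rho\,d\omega(z)$ is the entropy of a distribution on at most two points. This gives the second assertion.

(b) With $v=e^{i\theta+\xi/n}$, we have
\[
\frac{\Psi_{n,\theta}''}{\Psi_{n,\theta}'}(\xi)=\frac1n\Bigl(1+v\frac{\psi''}{\psi'}(v)\Bigr).
\]
If $\E$ is flat, then $\Psi_{n,\theta}\to\id$ in measure by Lemma~\ref{lem:compact}. Since $|\Psi''_{n,\theta}(1)|\le4$, we get \eqref{eq:bloch} along $r=e^{1/n}$. It follows for all $r$ because the integral means of $\psi''/\psi'$ are monotone.

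Conversely, assume \eqref{eq:bloch}. Then the integral of $|\Psi_{n,\theta}''/\Psi_{n,\theta}'|$ over $|\xi-1|<1/2$ tends to $0$ in $L^1(m)$. So every sequence of degrees has a subsequence along which $\Psi_{n,\theta}\to\id$ for a.e.\ $\theta$.

With at most two exceptions, each $\theta$ is interior to a closed arc $I$ with rational endpoints such that $\Psi$ extends to a quasiconformal homeomorphism of a neighbourhood of $iI$. The extended maps $\Psi_{n,\theta}$ form a normal family. Each limit is a homeomorphism of $\C$ equal to the identity on $\Re\xi\ge0$. The hypotheses of Lemma~\ref{lem:measure} therefore hold with $A=I$, and $\beta_{n,R}\to0$ a.e.\ along the subsequence. Hence $\E$ is flat.

(c) We have $v\psi''/\psi'=-\sum 2^ka_kv^{-2^k}$, so $\E$ is a quasidisk by Becker's criterion \cite{Becker}. If $a_k\to0$, then \eqref{eq:bloch} follows from the triangle inequality. Conversely, considering a single Fourier coefficient shows that at $r=1+2^{-k}$ the expression in \eqref{eq:bloch} is at least $c|a_k|$.

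If $\sum|a_k|^2=\infty$, the lacunary series $\log\psi'$ has finite radial limits almost nowhere \cite[Ch.~V]{Zyg}, so $\partial\E$ is not rectifiable.

Finally, let $n=2^j$, with $j$ in the middle of longer and longer runs of zeros. Then $\Psi_{n,\theta}\to\id$ for every $\theta$, and as in (b) we obtain $\beta_{n,R}\to0$ a.e.\ along this sequence. Proposition~\ref{prop:upper}, with $w=F=1$ and $J=0$, gives $\liminf\cW_n(\E)=1$. If $a_k\not\to0$, the full sequence does not tend to $1$.

(d) Suppose that $G_{n,\theta_n}\to G$ locally uniformly along some sequence. We claim that $\partial\{G>0\}$ contains no analytic arc.

If a disk misses $u_{n,\theta_n}(\partial\E)$ for infinitely many $n$, then $G$ is harmonic on it, hence positive or identically zero there. So every point of $\partial\{G>0\}$ is a limit of points of the magnified boundaries. Within a fixed disk, these boundaries are covered by a bounded number of similar copies of the von Koch arc with diameters in $[1,3]$. Along a subsequence, the copies converge to similar copies. By Baire's theorem, an analytic arc in $\partial\{G>0\}$ would have a subarc inside one of them. This is impossible, since every subarc of the von Koch arc has infinite length.

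By the claim and Lemma~\ref{lem:cone}, $\rho=1$ a.e., so $\nu(\E)=1$. By the claim and Lemma~\ref{lem:entire}, no subsequence of $\cW_n(\E)$ tends to $1$. \qed

\section{The Green's function at the scale of the degree}\label{sec:green}

From now on we normalize $\E$ so that $\psi(v)=v+O(1/v)$. Then $\Cap(\E)=1$, the set $\E$ lies in $\{|z|\le2\}$, and its diameter is at least $2$. Constants $C,c>0$ are absolute unless indicated otherwise, and $D(t,r)$ is the closed disk with centre $t$ and radius $r$.

\subsection{Distortion and compactness}
For $0<\Re s\le3$, the map $\Psi$ is univalent in the open disk with centre $s$ and radius $\Re s$. The theorems of Bieberbach and Koebe, together with Harnack's inequality for $g$, give
\begin{equation}\label{eq:koebe}
\Bigl|\frac{\Psi''}{\Psi'}(s)\Bigr|\le\frac4{\Re s},\qquad
\frac14\le\frac{\dist(\Psi(s),\E)}{|\Psi'(s)|\Re s}\le2 .
\end{equation}
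In particular, $\max_\theta|\tau_n(\theta)|\to0$. The maps \eqref{eq:local} satisfy
\[
\Psi_{n,\theta}(1)=\Psi_{n,\theta}'(1)=1,\qquad G_{n,\theta}(\Psi_{n,\theta}(\xi))=\Re\xi ,
\]
and by \eqref{eq:koebe} they form a normal family as $n\to\infty$.

Let $M(t,r):=\max_{D(t,r)}g$. For $t\in\E$ and $0<r\le s\le R_0$, we have
\begin{equation}\label{eq:beurling}
M(t,r)\le C(r/s)^{1/2}M(t,s),\qquad M(t,s)\le C\,\omega(D(t,2s)),
\end{equation}
where $C$ depends only on $R_0$. The first inequality follows from Beurling's projection theorem \cite[Ch.~III]{GM}.

For the second, recall that $\Delta g=2\pi\omega$. So the mean of $g$ over $\partial D(t,r)$ is $I(r)=\int_0^r\omega(D(t,x))\,dx/x$. Since $g\ge0$ is subharmonic,
\[
M(t,s)\le3I(2s)\le3M(t,\varepsilon s)+3\log(2/\varepsilon)\,\omega(D(t,2s)).
\]
For small $\varepsilon$, the first inequality allows us to absorb $3M(t,\varepsilon s)$.

\begin{lemma}\label{lem:compact}
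Suppose the functions $G_{n,\theta_n}$ are locally uniformly bounded as $n\to\infty$ along some sequence. Then along a subsequence $G_{n,\theta_n}\to G$ and $\Psi_{n,\theta_n}\to\Psi_\infty$ locally uniformly, and $G(\Psi_\infty(\xi))=\Re\xi$. On $\{G>0\}$ the limit is harmonic and the derivatives converge. If $G=\Lambda_\rho$ for some $\rho\in(0,1]$, then $\Psi_\infty=\id$.
\end{lemma}

\begin{proof}
By \eqref{eq:beurling}, the functions are uniformly small near the magnified set, and they are harmonic off it. Hence they are equicontinuous on compact sets, and all but the last assertion follow. If $G=\Lambda_\rho$, the image of $\Psi_\infty$ lies in the component of $\{G>0\}$ containing $1$. Thus $\Re\Psi_\infty(\xi)=\Re\xi$, and $\Psi_\infty(1)=1$ gives the claim.
\end{proof}

\subsection{A Marcinkiewicz inequality}
The next lemma takes the place of a smoothness assumption. For a finite positive measure $\sigma$ on $\{g\le1\}$, define
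\[
X_n\sigma(\theta):=n\int\Bigl(1+\frac{|t-z_n(\theta)|}{|\tau_n(\theta)|}\Bigr)^{-4}d\sigma(t),\qquad
Z_n(\theta):=\sup_{r\ge1}\ r^{-2}\max_{D(1,2r)}G_{n,\theta}^{1/2}.
\]

\begin{lemma}\label{lem:marc}
For every continuum and every $n\ge1$,
\[
\int Z_n\,dm\le C,\qquad\int(X_n\sigma)^{1/2}\,dm\le C\|\sigma\|^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $z=z_n(\theta)$, $d=|\tau_n(\theta)|$, $N(t,r)=nM(t,r)$ and $r(\theta,t)=d+|t-z|$. Note that $N(t,r(\theta,t))\ge ng(z)=1$. Put
\[
Y(\theta,t):=n\Bigl(\frac{d}{r(\theta,t)}\Bigr)^2N\bigl(t,r(\theta,t)\bigr)^{-1/2}.
\]
We first show that
\begin{equation}\label{eq:Y}
\int Y(\theta,t)\,dm(\theta)\le C\qquad\text{whenever }g(t)\le1 .
\end{equation}
All radii that occur here are bounded by an absolute constant.

Suppose $r(\theta,t)\le2s$. Then $\Psi$ maps the segment $\{x+i\theta:|nx-1|<1/2\}$ into $D(t,Cs)$, and $|\Psi'|\ge cnd$ on that segment. Since $\psi$ is injective, comparing areas gives
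\[
n\int_{\{r(\theta,t)\le2s\}}d^2\,dm\le Cs^2.
\]
Let $s_0=\min_\theta r(\theta,t)$. Then $N(t,s_0)\ge1$, and by \eqref{eq:koebe} some $t_0\in\E$ has $|t-t_0|\le2s_0$. Applying \eqref{eq:beurling} at $t_0$ gives $N(t,r)\ge c(r/s_0)^{1/2}$ for $r\ge s_0$. So the set where $2^js_0\le r(\theta,t)<2^{j+1}s_0$ contributes at most $C2^{-j/4}$ to the integral. This proves \eqref{eq:Y}.

Next, $Z_n(\theta)=\sup_{r\ge d}(d/r)^2N(z,2r)^{1/2}$. Since $g$ grows logarithmically, the supremum is attained at some $r\le C$. By maximality,
\[
N(z,22r)\le11^4N(z,2r).
\]
Choose $t_0\in\E$ with $|t_0-z|\le2r$. By \eqref{eq:beurling},
\[
N(z,2r)\le N(t_0,4r)\le Cn\,\omega(D(t_0,8r)).
\]
For $t\in D(t_0,8r)$ we have $r(\theta,t)\le11r$ and $N(t,r(\theta,t))\le N(z,22r)$. Therefore
\[
\int Y(\theta,t)\,d\omega(t)\ge c\,(d/r)^2N(z,2r)^{-1/2}\,n\,\omega(D(t_0,8r))\ge cZ_n(\theta).
\]
Integrating in $\theta$ and using \eqref{eq:Y} proves the first inequality.

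Finally, $N(t,r(\theta,t))\le N(z,2r(\theta,t))$ gives $X_n\sigma(\theta)\le Z_n(\theta)\int Y(\theta,t)\,d\sigma(t)$. The second inequality now follows from the first, from \eqref{eq:Y}, and from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Two-sided points}
After discarding a null set of angles, we may assume that $\cA(z)=\gamma^{-1}(z)$ whenever $z$ is a value of $\gamma$. Let $\Theta_1=\{\rho=1\}$ and $\Theta_2=\{\rho<1\}$; their images under $\gamma$ are disjoint. For $\theta\in\Theta_2$, let $\theta^*$ be the other side of $\gamma(\theta)$. Let $\Theta_d$ be the set of $\theta$ for which $\Psi'$ has a finite non-zero angular limit $\tau(\theta)$ at $i\theta$.

\begin{lemma}\label{lem:measure}
Let $A$ be a Borel set on which $\gamma$ is injective. The following holds for a.e.\ $\theta\in A$. Suppose that, along some sequence of degrees,
\begin{itemize}
\item $\Psi_{n,\theta}\to\id$ and $u_{n,\theta}(\gamma(\theta))\to0$;
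\item the image of $n\,m|_A$ under $u_{n,\theta}\circ\gamma$ tends vaguely to the measure $dy/2\pi$ on the imaginary axis.
\end{itemize}
Then $G_{n,\theta}\to\Lambda_{\rho(\theta)}$ locally uniformly along that sequence.
\end{lemma}

\begin{proof}
The image of $m|_A$ under $\gamma$ has a density with respect to $\omega$, whose value at $\gamma(\theta)$ is $\rho(\theta)$. For a.e.\ $\theta\in A$, the point $\gamma(\theta)$ is a Lebesgue point of this density with respect to $\omega$. For such $\theta$, the image of $n\omega$ under $u_{n,\theta}$ tends vaguely to $dy/(2\pi\rho(\theta))$.

By \eqref{eq:beurling}, the functions $G_{n,\theta}$ are locally bounded. Any limit $G$ equals $\Re u$ in the right half-plane and satisfies $\Delta G=dy/\rho(\theta)$. In the left half-plane $G$ is non-negative and harmonic with zero boundary values, so it is a multiple of $|\Re u|$. The value of $\Delta G$ determines the multiple.
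\end{proof}

\begin{lemma}\label{lem:cone}
For a.e.\ $\theta\in\Theta_d$, we have $G_{n,\theta}\to\Lambda_{\rho(\theta)}$, or equivalently
\begin{equation}\label{eq:coneblow}
n\,g\bigl(\gamma(\theta)+\tau(\theta)u/n\bigr)\longrightarrow\Lambda_{\rho(\theta)}(u),
\end{equation}
locally uniformly. Almost every $\theta\in\Theta_2$ belongs to $\Theta_d$ and satisfies
\begin{equation}\label{eq:opposite}
\rho(\theta)\tau(\theta)=-\rho(\theta^*)\tau(\theta^*).
\end{equation}
\end{lemma}

\begin{proof}
By Egorov's theorem, $\Theta_d$ is, up to a null set, a countable union of compact sets $A$ on which the angular convergence of $\Psi'$ is uniform. On such a set,
\[
\gamma(\theta')-\gamma(\theta)=i\tau(\theta)(\theta'-\theta)+o(|\theta'-\theta|)
\]
uniformly. After subdividing, $\gamma$ is bi-Lipschitz on $A$. The hypotheses of Lemma~\ref{lem:measure} then hold at every density point of $A$, and the first assertion follows.

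For the second we argue as in \cite{BCGJ}. By a theorem of Makarov and Pommerenke \cite{Mak,Pom86}, after removal of a null set the complement of $\Theta_d$ is mapped by $\gamma$ onto a set of zero length. Suppose $m(\Theta_2\setminus\Theta_d)>0$. Then there are disjoint closed arcs $I_1,I_2$ and a set $B$ of zero length such that $\omega(B)>0$ and $m_z(I_1)\,m_z(I_2)>0$ for $z\in B$.

Enlarge $I_1,I_2$ to disjoint open arcs $I_1',I_2'$. Let $\omega_j$ be a harmonic measure of the simply connected domain $\Psi(\{0<\Re s<1,\ \Im s\in I_j'\})$. It dominates a positive multiple of the image of $m|_{I_j}$. The two domains are disjoint, so the Ahlfors--Beurling distortion estimate \cite[Ch.~IV]{GM} gives
\[
\omega_1(D(z,r))\,\omega_2(D(z,r))=O(r^2),\qquad z\in B.
\]
By differentiation of measures, $\omega(D(z,r))=O(r)$ for $\omega$-a.e.\ $z\in B$. Since $B$ has zero length, $\omega(B)=0$, a contradiction.

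Thus \eqref{eq:coneblow} holds at both $\theta$ and $\theta^*$ for a.e.\ $\theta\in\Theta_2$. Comparing the zero sets of the two limits shows that $\tau(\theta^*)/\tau(\theta)$ is real. It is negative because $\psi$ is injective. Comparing slopes gives \eqref{eq:opposite}.
\end{proof}

\section{Limits of normalized polynomials}\label{sec:limits}

\subsection{The lower bound}

\begin{proposition}\label{prop:lower}
Let $P_n\in\cP_n$ satisfy $\|wP_n\|_\E\le1$. Then the functions $F_n=P_n\phi^{-n}$ are uniformly bounded in $\Omega$, and every limit point $F$ belongs to $\cB(w)$. Moreover, every $F\in\cB(w)$ satisfies $|F(z_0)|\le S_{w,z_0}(z_0)$, with equality only for unimodular multiples of $S_{w,z_0}$.
\end{proposition}

\begin{proof}
Let $V$ be the continuous function on $\overline\C$ that equals $-\log w$ on $\E$ and is harmonic in $\Omega$. By the maximum principle, $|P_n|\le e^{ng+V}$. This gives the uniform bound, and also the inequality defining $\cB(w)$ at the one-sided points.

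Pass to a subsequence with $F_n\to F$. For any measurable $\ell>0$,
\begin{equation}\label{eq:weak}
F_n[\ell(\theta)/n+i\theta]\longrightarrow F[i\theta]\quad\text{weak-star in }L^\infty(m).
\end{equation}
For constant $\ell$ this is seen on Fourier coefficients, and it follows for $\ell$ with countably many values. The general case follows because, by Cauchy's estimate, the left side is Lipschitz in $\log\ell$, uniformly in $n$.

Fix $\theta\in\Theta_2$ as in Lemma~\ref{lem:cone}, and write $t=\gamma(\theta)$, $\rho=\rho(\theta)$ and $\rho^*=1-\rho$. The polynomials $w(t)P_n(t+\rho\tau(\theta)u/n)$ form a normal family, and each limit $f$ satisfies
\[
|f(u)|\le\exp\bigl(\rho(\Re u)^++\rho^*(\Re u)^-\bigr).
\]
Hence $f_1(u)=f(u)e^{(\rho^*-\rho)u/2}$ is bounded by $e^{|\Re u|/2}$.

By the Duffin--Schaeffer inequality \cite[\S6.2]{Boas}, an entire function with this bound which is real on the imaginary axis is bounded by $\cosh(\Re u/2)$. Apply this to $\frac12\bigl(\alpha f_1(u)+\overline{\alpha f_1(-\bar u)}\bigr)$ with $|\alpha|=1$, and maximize over $\alpha$. For $L>0$ we get $|f_1(L)|+|f_1(-L)|\le2\cosh(L/2)$, that is,
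\[
e^{-\rho L}|f(L)|+e^{-\rho^*L}|f(-L)|\le1+e^{-L}.
\]
In view of \eqref{eq:opposite}, this means that
\[
\limsup_{n\to\infty}\ w(t)\sum_{\vartheta\in\cA(t)}\bigl|F_n[L\rho(\vartheta)/n+i\vartheta]\bigr|\le1+e^{-L}.
\]
The definition of $\rho$ gives the identity
\begin{equation}\label{eq:fibre}
\int\frac{\varphi}{\rho}\,dm=\int\sum_{\vartheta\in\cA(z)}\varphi(\vartheta)\,d\omega(z),\qquad\varphi\ge0,
\end{equation}
and in particular $1/\rho\in L^1(m)$. Using \eqref{eq:weak} with $\ell=L\rho$, weak-star lower semicontinuity and Fatou's lemma, we obtain
\[
\int_Bw(z)\sum_{\vartheta\in\cA(z)}|F[i\vartheta]|\,d\omega(z)\le(1+e^{-L})\,\omega(B)
\]
for every Borel set $B$ of two-sided points. Letting $L\to\infty$ shows that $F\in\cB(w)$.

Finally, let $F\in\cB(w)$ and write $S=S_{w,z_0}$. By Jensen's inequality and the analogue of \eqref{eq:fibre} for $m^{z_0}$,
\[
\log\frac{|F(z_0)|}{S(z_0)}\le\int\log\Bigl|\frac FS\Bigr|\,dm^{z_0}\le\log\int\frac{(w\circ\gamma)\,|F|}{\rho_{z_0}}\,dm^{z_0}\le0 .
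\]
Equality forces $F$ to be outer with $|F|=|S|$ a.e.
\end{proof}

Take $P_n=T_n/\|T_n\|_\E$. Then $F_n(\infty)=1/\cW_n(\E)$, while $S_{1,\infty}(\infty)=1/\nu(\E)$. Hence $\liminf\cW_n(\E)\ge\nu(\E)$.

\subsection{Cauchy transforms of annihilating measures}
Let $\mu$ be a complex measure on $\E$ with $\|\mu\|\le1$ that annihilates $\cP_{n-1}$. Its Cauchy transform $h(z)=\int d\mu(t)/(z-t)$ is $O(z^{-n-1})$ at infinity, so
\[
H(s):=e^{ns}h(\Psi(s))\Psi'(s)=\sum_{j\ge0}H_je^{-js},\qquad\Re s>0 .
\]
Let $\mu_{n,\theta}$ be the image of $n\mu$ under $u_{n,\theta}$, and let $h_{n,\theta}$ be its Cauchy transform. Then
\begin{gather}
H(i\theta+\xi/n)=e^{in\theta}e^\xi\,h_{n,\theta}(\Psi_{n,\theta}(\xi))\,\Psi_{n,\theta}'(\xi),\label{eq:Hlocal}\\
\int(1+|t-1|)^{-4}\,d|\mu_{n,\theta}|(t)=X_n|\mu|(\theta).\notag
\end{gather}
If $a$ is off the support of $\mu_{n,\theta}$ and $p_a$ is the quadratic Taylor polynomial of $h_{n,\theta}$ at $a$, then
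\begin{equation}\label{eq:taylor}
h_{n,\theta}(u)=p_a(u)+\int\Bigl(\frac{u-a}{t-a}\Bigr)^3\frac{d\mu_{n,\theta}(t)}{u-t}.
\end{equation}
We also introduce the maximal function
\[
H^*(\theta):=\sup_{2\le\Re\xi\le4}(1+|\Im\xi|)^{-3}\,|H(i\theta+\xi/n)|.
\]

\begin{lemma}\label{lem:cauchy}
There is an absolute constant $k$ such that, for $n\ge k$,
\[
\int(H^*)^{1/2}\,dm\le C\qquad\text{and}\qquad|H_j|\le Ce^{2j}\quad(j\ge0).
\]
\end{lemma}

\begin{proof}
Let $I=\int|H(1/n+i\theta)|^{1/2}\,dm$. The means of $|H|^{1/2}$ over the lines $\Re s=x\ge1/n$ are at most $I$. For $2\le k\le n$, put
\[
H^\sharp(\theta)=\max_{|\xi-k|\le k/4}|H(i\theta+\xi/n)|.
\]
The area submean inequality for $|H|^{1/2}$ and Fubini's theorem give
\[
\int(H^\sharp)^{1/2}\,dm\le CI,\qquad\int(H^*)^{1/2}\,dm\le CI,\qquad\sup_{\Re s\ge2}|H|^{1/2}\le CI .
\]
It therefore suffices to show that $I\le C$.

Take $a=\Psi_{n,\theta}(k)$. Integrating \eqref{eq:koebe} gives $k^{-4}\le|\Psi_{n,\theta}'(k)|\le k^4$ and $|a-1|\le k^5$. By Koebe's theorem, the image of $\{|\xi-k|<k/4\}$ contains the open disk of radius $k^{-3}/16$ about $a$. On that disk, \eqref{eq:Hlocal} gives $|h_{n,\theta}|\le Ck^4e^{-3k/4}H^\sharp(\theta)$. Cauchy's estimates then yield
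\[
|p_a(1)|\le Ck^{20}e^{-3k/4}H^\sharp(\theta).
\]
On the support of $\mu_{n,\theta}$ we have $|t-1|\ge1/4$ and $|t-a|\ge k^{-3}/4$. So \eqref{eq:taylor} at $u=1$ gives
\[
|H(1/n+i\theta)|\le Ck^{20}e^{-3k/4}H^\sharp(\theta)+C_k\,X_n|\mu|(\theta).
\]
Take square roots and integrate, using Lemma~\ref{lem:marc}. If $k$ is a sufficiently large absolute constant, the result is $I\le I/2+C$. Since $I$ is finite, the lemma follows.
\end{proof}

Since $H_0=\int t^n\,d\mu$, the lemma and duality show in passing that $\cW_n(\E)\le C$.

To obtain exact constants, we smooth $H$. Fix a real even function $\chi\in C_c^\infty(-\frac14,\frac14)$ with $\int\chi^2=1$, and put
\[
\kappa(\xi):=\Bigl(\int\chi(\eta)e^{\eta\xi}\,d\eta\Bigr)^2,\qquad q(\xi):=e^\xi\kappa(\xi).
\]
For every $p$, we have $|q(\xi)|\le C_pe^{\Re\xi/2}(1+|\xi|)^{-p}$ in the half-plane $\Re\xi\le3$. By Plancherel's theorem,
\begin{equation}\label{eq:qmass}
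\frac1{2\pi}\int_\R|q(x+iy)|\,dy=e^x\int\chi(\eta)^2e^{2\eta x}\,d\eta\le1,\qquad x\le0 .
\end{equation}
Define
\begin{equation}\label{eq:Htilde}
\widetilde H(\theta):=\frac1{2\pi i}\int_{\Re\xi=3}H(i\theta+\xi/n)\,\kappa(\xi)\,d\xi=\sum_{j\ge0}(\chi*\chi)(j/n)\,H_je^{-ij\theta}.
\end{equation}
Then $|\widetilde H|\le CH^*$, and $(\chi*\chi)(0)=1$. For $R\ge1$, let $q_R$ be $|q|$ times a continuous cut-off, with values in $[0,1]$, which equals $1$ on $D(0,R)$ and vanishes off $D(0,R+1)$.

\begin{lemma}\label{lem:local}
Let $\mu$ vary with $n$. Suppose that, along some sequence, $\Psi_{n,\theta_n}\to\id$, $H^*(\theta_n)\le L$ and $X_n|\mu|(\theta_n)\le L$. Then
\[
\limsup\Bigl(|\widetilde H(\theta_n)|-\int q_R\,d|\mu_{n,\theta_n}|\Bigr)\le\frac{CL}R .
\]
\end{lemma}

\begin{proof}
We may pass to subsequences. Each compact subset of the right half-plane eventually misses the support of $\mu_{n,\theta_n}$. So we may assume that the measures $(t-3)^{-4}\mu_{n,\theta_n}$ converge weak-star on $\overline\C$. Then $\mu_{n,\theta_n}$ converges vaguely in $\C$ to a measure $\mu_\infty$ on $\{\Re t\le0\}$ with $\int(1+|t-1|)^{-4}\,d|\mu_\infty|\le L$.

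By \eqref{eq:Hlocal}, the functions $h_{n,\theta_n}$ are bounded near $3$, so we may also assume that their Taylor polynomials at $3$ converge. By \eqref{eq:taylor}, $h_{n,\theta_n}$ then converges locally uniformly in the right half-plane to
\[
h_\infty(u)=p(u)+\int\Bigl(\frac{u-3}{t-3}\Bigr)^3\frac{d\mu_\infty(t)}{u-t}.
\]
Here $p$ is a polynomial, whose cubic term accounts for any mass at infinity.

The bound on $H^*$ allows dominated convergence in \eqref{eq:Htilde}, so
\[
e^{-in\theta_n}\widetilde H(\theta_n)\longrightarrow\frac1{2\pi i}\int_{\Re\xi=3}q(\xi)h_\infty(\xi)\,d\xi=\int q\,d\mu_\infty .
\]
For the last equality, use Fubini's theorem and move the line of integration to the left. Polynomials contribute $0$, and $1/(\xi-t)$ contributes $q(t)$.

The part of $\int q\,d\mu_\infty$ removed by the cut-off is at most $CL/R$ in modulus. The remaining part is at most $\liminf\int q_R\,d|\mu_{n,\theta_n}|$.
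\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
Suppose that, for every $R$, $\beta_{n,R}\to0$ in measure as $n\to\infty$ along a set $\cN$. Let $F\in\cB(w)$ and $J\ge0$. Then there are $P_n\in\cP_{n+J}$ such that
\[
P_n\phi^{-n-J}=F+O(z^{-J-1})\ \text{ at }\infty,\qquad\limsup_{n\in\cN}\|wP_n\|_\E\le1 .
\]
\end{proposition}

\begin{proof}
By scaling, we may assume $w\le1$. Let $P_n^0$ be the polynomial part of $F\phi^{n+J}$. Every element of $P_n^0+\cP_{n-1}$ has the required expansion, and we take $P_n$ to be one of least weighted norm.

By the Hahn--Banach theorem, $\|wP_n\|_\E=|\int P_n^0\,d\mu|$ for some $\mu$ that annihilates $\cP_{n-1}$ and satisfies $\int w^{-1}\,d|\mu|\le1$. Writing $\int P_n^0\,d\mu=\frac1{2\pi i}\oint P_n^0h\,dz$, we find
\[
\|wP_n\|_\E=|\langle FH\rangle_J|,
\]
where $\langle\,\cdot\,\rangle_J$ denotes the coefficient of $e^{-Js}$.

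\emph{Step 1: good angles.} Fix $\delta>0$. By the theorems of Egorov and Lusin and Lemma~\ref{lem:cone}, there are compact sets $K_1\subset\Theta_1$ and $K_2\subset\Theta_2\cap\Theta_d$ whose union $K$ has measure greater than $1-\delta$ and satisfies the following:
\begin{itemize}
\item $z_n\to\gamma$ uniformly on $K$, and $n\tau_n\to\tau$ uniformly on $K_2$;
\item $\rho$ and $F[i\theta]$ are continuous on $K$;
\item the inequality defining $\cB(w)$ holds at every point of $\gamma(K)$.
\end{itemize}
Let $R_n\to\infty$ sufficiently slowly, and put
\[
\cG_n=\{\theta\in K:\ \beta_{n,R_n}(\theta)\le1/R_n,\ H^*(\theta)\le L,\ X_n|\mu|(\theta)\le L\}.
\]
By Lemmas~\ref{lem:marc} and~\ref{lem:cauchy}, we can fix $L=L(\delta)$ so that $m(\cG_n)>1-2\delta$ for large $n\in\cN$. By Lemmas~\ref{lem:compact} and~\ref{lem:local},
\begin{equation}\label{eq:pointwise}
|\widetilde H(\theta)|\le n\int q_R(u_{n,\theta}(t))\,d|\mu|(t)+\frac{CL}R+o(1)\quad\text{uniformly on }\cG_n .
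\end{equation}

\emph{Step 2: counting overlaps.} We claim that, for fixed $R$ and arbitrary $t_n\in\E$,
\begin{equation}\label{eq:overlap}
\limsup_{n\in\cN}\ w(t_n)\,n\int_{\cG_n}|F[i\theta]|\,q_R(u_{n,\theta}(t_n))\,dm(\theta)\le1 .
\end{equation}
Only the set $A_n=\{\theta\in\cG_n:|u_{n,\theta}(t_n)|\le R+1\}$ contributes, and we may assume it is non-empty. Choose $\theta_n\in A_n$ with $|\tau_n(\theta_n)|\ge\frac12\sup_{A_n}|\tau_n|$, and work in the coordinate $u=u_{n,\theta_n}$.

Along a subsequence, $\theta_n\to\theta_0\in K$ and $u(t_n)\to t_0$. Then $t_n\to\gamma(\theta_0)$, $G_{n,\theta_n}\to\Lambda_{\rho(\theta_0)}$ and $\Lambda_{\rho(\theta_0)}(t_0)=0$. Put $\lambda=(1-\rho(\theta_0))/\rho(\theta_0)$.

By the choice of $\theta_n$, the points $u(z_n(\theta))$ with $\theta\in A_n$ lie in a fixed square, on the level curve $G_{n,\theta_n}=1$. In a large square this curve consists of an arc converging smoothly to the line $\Re u=1$ and, if $\lambda>0$, a second arc converging smoothly to $\Re u=-1/\lambda$. Along the level curve,
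\[
\frac{\tau_n(\theta)}{\tau_n(\theta_n)}=\frac1{2\,\partial_uG_{n,\theta_n}},\qquad n\,dm(\theta)=\frac{|\nabla G_{n,\theta_n}|\,|du|}{2\pi}.
\]
In particular, $\theta$ varies by $O(1/n)$ along each arc.

On the first arc, $\theta\to\theta_0$. At the point of that arc near $1+iy$, we have $u_{n,\theta}(t_n)\to t_0-iy$. Since $\Re t_0\le0$, \eqref{eq:qmass} shows that this arc contributes at most $w(\gamma(\theta_0))|F[i\theta_0]|$ to \eqref{eq:overlap}.

Suppose the second arc contains points coming from $A_n$ for infinitely many $n$. Along a further subsequence, its parameters tend to some $\theta_1\in K$ with $\gamma(\theta_1)=\gamma(\theta_0)$. Since $\lambda>0$, both angles belong to $K_2$. Hence $\tau(\theta_1)/\tau(\theta_0)=-1/\lambda$, and so $\theta_1\ne\theta_0$.

At the point of the second arc near $-1/\lambda+iy$, we have $u_{n,\theta}(t_n)\to-\lambda(t_0-iy)$, while $n\,dm$ tends to $\lambda\,dy/2\pi$. Here $\Re t_0=0$. By \eqref{eq:qmass}, this arc contributes at most $w(\gamma(\theta_0))|F[i\theta_1]|$. The two contributions add up to at most $1$, because $F\in\cB(w)$. This proves \eqref{eq:overlap}.

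Multiply \eqref{eq:pointwise} by $|F|$, integrate over $\cG_n$, and use \eqref{eq:overlap} together with $\int w^{-1}d|\mu|\le1$. Letting $n\to\infty$ and then $R\to\infty$, we obtain
\begin{equation}\label{eq:good}
\limsup_{n\in\cN}\int_{\cG_n}|F\widetilde H|\,dm\le1 .
\end{equation}

\emph{Step 3: the remaining angles.} Let $O_n$ be the outer function, positive at infinity, with boundary modulus $1$ on $\cG_n$ and $\min(1,1/|\widetilde H|)$ elsewhere. By $\log^+x\le4x^{1/4}$, the Cauchy--Schwarz inequality and Lemma~\ref{lem:cauchy},
\[
-\log O_n(\infty)=\int_{\cG_n^c}\log^+|\widetilde H|\,dm\le C\delta^{1/2}.
\]
Consequently $\|O_n-1\|_{L^2(m)}^2\le2-2O_n(\infty)\le C\delta^{1/2}$.

The coefficients $H_0,\dots,H_J$ are bounded, and by \eqref{eq:Htilde} they differ from those of $\widetilde H$ by $o(1)$. Hence, with $C'$ depending only on $F$ and $J$,
\[
|\langle FH\rangle_J|\le|\langle O_nF\widetilde H\rangle_J|+C'\delta^{1/4}+o(1)\le\int_{\cG_n}|F\widetilde H|\,dm+2\delta\|F\|_\infty+C'\delta^{1/4}+o(1).
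\]
We conclude by applying \eqref{eq:good} and letting $\delta\to0$.
\end{proof}

\section{The converse}\label{sec:converse}

\subsection{Entire functions}
When the lower bound is attained, the Chebyshev polynomials continue the magnified conformal map across the boundary.

\begin{lemma}\label{lem:entire}
Suppose $\cW_n(\E)\to\nu(\E)$ along a set $\cN$, and let $B_n\subset\Theta_1$ be Borel sets with $\inf_{n\in\cN}m(B_n)>0$. Then there are $\theta_n\in B_n$ and a non-constant entire function $f$ such that, along a subsequence,
\[
G_{n,\theta_n}\longrightarrow\log^+|f|\quad\text{locally uniformly},\qquad\log^+|f(u)|=O(|u|^4)\ \text{ at }\infty.
\]
If also $\cW_{\lfloor\sqrt2n\rfloor}(\E)\to\nu(\E)$ along $\cN$, then $f$ can be chosen without zeros.
\end{lemma}

\begin{proof}
Let $n'=\lfloor\alpha n\rfloor$, with $\alpha=1$ for the first assertion and $\alpha=\sqrt2$ for the second. Put $P_n=T_n/\|T_n\|_\E$ and $F_n=P_n\phi^{-n}$, so that $|F_n|\le1$.

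By the equality case in Proposition~\ref{prop:lower}, $F_n\to S:=S_{1,\infty}$ along $\cN$. Hence $F_n[1/n+i\theta]\to S[i\theta]$ weakly in $L^2(m)$. On $\Theta_1$ the limit is unimodular, so there the convergence is strong. The same holds for $F_{n'}[1/n+i\theta]$. We can therefore choose $\eta_n\to0$ so that the set
\[
A_n=\bigl\{\theta:\ \min\bigl(|F_n[1/n+i\theta]|,\,|F_{n'}[1/n+i\theta]|\bigr)<1-\eta_n\bigr\}
\]
satisfies $m(A_n\cap\Theta_1)\to0$.

We claim that $A_n$ is negligible near a typical one-sided point. Precisely, for each $R$,
\[
Q_{n,R}(\theta):=n\,m\{\theta'\in A_n:\ |z_n(\theta')-z_n(\theta)|\le R|\tau_n(\theta)|\}
\]
tends to $0$ in measure on $\Theta_1$.

To see this, take compact sets $K_j\subset\Theta_j$ with $m(\Theta_j\setminus K_j)<\delta$ on which $z_n\to\gamma$ uniformly. The compact sets $\gamma(K_1)$ and $\gamma(K_2)$ are disjoint. So for $\theta\in K_1$ and large $n$, no $\theta'\in K_2$ is counted by $Q_{n,R}(\theta)$. Thus $Q_{n,R}\le(1+R)^4X_n\sigma$ on $K_1$, where $\sigma$ is the image of $m|_{A_n\setminus K_2}$ under $z_n$. Since $\|\sigma\|\le\delta+o(1)$, the claim follows from Lemma~\ref{lem:marc} on letting $\delta\to0$.

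By the claim and Lemma~\ref{lem:marc}, we can pick $\theta_n\in B_n$ such that $Z_n(\theta_n)$ is bounded and $Q_{n,R}(\theta_n)\to0$ for every $R$. Along a subsequence, $G_{n,\theta_n}\to G=O(|u|^4)$. In the coordinate $u_{n,\theta_n}$, the polynomials $P_n$ and $P_{n'}$ converge along a further subsequence to entire functions $f$ and $\tilde f$, with
\[
|f|\le e^G,\qquad|\tilde f|\le e^{\alpha G}.
\]

We show that both inequalities are equalities at every point $u_0$ with $G(u_0)>0$. For large $n$ we can write $u_0=\Psi_n^\sharp(c_n)$, where
\[
\Psi_n^\sharp(\xi)=u_{n,\theta_n}\bigl(\Psi(i\theta_n'+\xi/n)\bigr)
\]
for a suitable angle $\theta_n'$, and $c_n\to G(u_0)$. By \eqref{eq:koebe}, a subsequence of $\Psi_n^\sharp$ converges locally uniformly in the right half-plane. The limit $\Psi^\sharp$ satisfies $G(\Psi^\sharp(\xi))=\Re\xi$.

The points $\Psi_n^\sharp(1+iy)$ with $|y|\le1$ stay in a fixed disk, and $Q_{n,R}(\theta_n)\to0$. So for large $n$ there is $y_n\in[-1,1]$ with $\theta_n'+y_n/n\notin A_n$. It follows that the analytic functions
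\[
e^{-\xi}f(\Psi^\sharp(\xi))\qquad\text{and}\qquad e^{-\alpha\xi}\tilde f(\Psi^\sharp(\xi)),
\]
which are bounded by $1$, attain modulus $1$ at an interior point. They are therefore unimodular constants. Taking $\xi=G(u_0)$ gives the two equalities at $u_0$.

Thus $G=\log^+|f|$. The function $f$ is not constant, since $G(\Psi^\sharp(\xi))=\Re\xi$. Moreover, $\log|\tilde f|=\alpha\log|f|$ on an open set, so
\[
\tilde f'/\tilde f=\alpha\,f'/f\quad\text{in }\C .
\]
Logarithmic derivatives have integer residues. Hence for $\alpha=\sqrt2$ the function $f$ has no zeros.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The lower bound was established after Proposition~\ref{prop:lower}.

\emph{(i) implies (iv).} Apply Proposition~\ref{prop:upper} for each $J$. A diagonal argument gives $P_n\in\cP_n$ with $\|wP_n\|_\E\le1+o(1)$ such that $P_n\phi^{-n}-F$ vanishes at infinity to an order tending to infinity. Divide $P_n$ by $\max(1,\|wP_n\|_\E)$ and apply Montel's theorem.

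\emph{(iv) implies (iii).} We have $S_{w,z_0}\in\cB(w)$. By (iv) and the extremal property of residual polynomials, the lower limit of the values of $b^nR_n^{\E,w}(\cdot,z_0)$ at $z_0$ is at least $S_{w,z_0}(z_0)$. By Proposition~\ref{prop:lower}, the only possible limit point of these functions is $S_{w,z_0}$.

\emph{(iii) implies (ii).} Take $w\equiv1$ and $z_0=\infty$, and evaluate at infinity.

\emph{(ii) implies (i).} Suppose that (ii) holds and (i) fails. By Lemma~\ref{lem:cone}, there are $R,\varepsilon>0$ such that the set
\[
D_n=\{\theta\in\Theta_1:\beta_{n,R}(\theta)>\varepsilon\}
\]
has measure at least $\varepsilon$ for infinitely many $n$. Let $B_n$ consist of those $\theta\in D_n$ for which
\begin{equation}\label{eq:density}
m(D_n\cap I)\ge\frac\varepsilon4\,m(I)\quad\text{for every open arc }I\ni\theta .
\end{equation}
Each compact subset of $D_n\setminus B_n$ is covered, with overlap at most two, by finitely many arcs that violate this inequality. So $m(D_n\setminus B_n)\le\varepsilon/2$, and $m(B_n)\ge\varepsilon/2$.

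Lemma~\ref{lem:entire} provides $\theta_n\in B_n$ and an entire function $p$ such that $G_{n,\theta_n}\to(\Re p)^+$ along a subsequence. The growth bound and the Borel--Carath\'eodory inequality show that $p$ is a polynomial, and it is not constant.

By Lemma~\ref{lem:compact}, we may also assume that $\Psi_{n,\theta_n}\to\Psi_\infty$. After adding an imaginary constant to $p$, we have $p(\Psi_\infty(\xi))=\xi$. Put $u_y=\Psi_\infty(1+iy)$. Then $\Psi_\infty'(1+iy)=1/p'(u_y)$, and $u_y\to\infty$ as $|y|\to\infty$. Locally uniformly in $y$ and $u$,
\begin{align*}
G_{n,\theta_n+y/n}(u)&=G_{n,\theta_n}\bigl(\Psi_{n,\theta_n}(1+iy)+\Psi_{n,\theta_n}'(1+iy)(u-1)\bigr)\\
&\longrightarrow\Bigl(\Re\,p\Bigl(u_y+\frac{u-1}{p'(u_y)}\Bigr)\Bigr)^+ .
\end{align*}
For $j\ge2$, the quotient $p^{(j)}/(p')^j$ tends to $0$ at infinity. So as $|y|\to\infty$, the last expression tends to $(\Re u)^+$ uniformly for $|u|\le R$.

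Hence there is $Y>0$ with the following property: for each $Y'>Y$ and all large $n$ in the subsequence, $\theta_n+y/n\notin D_n$ whenever $Y\le|y|\le Y'$. For $Y'>4Y/\varepsilon$, this contradicts \eqref{eq:density} on the arc $I=(\theta_n-Y'/n,\theta_n+Y'/n)$. \qed

\begin{remark}
When $\E$ is not flat in measure, Theorem~\ref{thm:main} shows that $\limsup\cW_n(\E)>\nu(\E)$, but it does not identify the limit points. In particular, we do not decide whether the Widom factors of the von Koch arc converge. Disconnected sets, and the upper semicontinuous weights allowed in the conjecture of \cite{BEZ}, are not treated here.
\end{remark}

\end{document}
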